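\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage{times}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\newtheorem{corollarya}[theorema]{Corollary}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\def\cA{\mathcal{A}} \def\cB{\mathcal{B}} \def\cC{\mathcal{C}}
\def\cD{\mathcal{D}} \def\cE{\mathcal{E}} \def\cG{\mathcal{G}}
\def\cK{\mathcal{K}} \def\cP{\mathcal{P}} \def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}} \def\cT{\mathcal{T}} \def\cU{\mathcal{U}}
\def\cX{\mathcal{X}} \def\cY{\mathcal{Y}}
\def\Prob{\mathbb{P}} \def\Exp{\mathbb{E}}

\title{Positive metric entropy for billiards in circular polygons}
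\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A circular polygon is a closed strictly convex $C^1$ curve made of finitely many circular arcs. We prove that there are open sets of circular polygons whose billiards have positive entropy with respect to the Liouville measure. If a circular polygon with a bounded number of arcs is close enough to a long stadium, then one ergodic component with non-zero Lyapunov exponents fills nearly all of its phase space, and its entropy is close to that of the stadium. The same holds on a $C^6$-open set of curves of positive curvature, which contains real-analytic curves. This solves both parts of a problem of Gutkin. No parameter is excluded and elliptic islands are allowed.
\end{abstract}

\noindent\textbf{Keywords:} Billiards, circular polygons, metric entropy, Lyapunov exponents, coexistence

\section{Introduction}

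Let $\Gamma$ be a closed convex plane curve. The \emph{billiard map} $f$ takes each oriented chord of $\Gamma$ to the next one under the law of reflection, and it preserves the Liouville measure. We write $h(\Gamma)$ for the Kolmogorov--Sinai entropy of $f$ with respect to the normalised Liouville measure. For all the tables in this paper, $h(\Gamma)$ is the integral of the largest Lyapunov exponent~\cite{KS}. So $h(\Gamma)>0$ means that a randomly chosen trajectory is exponentially unstable with positive probability.

The \emph{stadium} $\Sigma_L$ is the set of points at distance one from the segment $[-L/2,L/2]\times\{0\}$. Bunimovich~\cite{Bu} proved that its billiard is ergodic and has positive entropy. The stadium has two flat sides and is not $C^2$. Gutkin~\cite[Problem~2]{Gu} asked for a table with positive entropy that is (a)~strictly convex and $C^1$, or (b)~convex and $C^2$.

The classical candidates for (a) are the \emph{circular polygons}: closed strictly convex $C^1$ curves, other than circles, that consist of finitely many circular arcs. Numerical experiments since Benettin and Strelcyn~\cite{BS} show a large chaotic sea in these tables; see also~\cite{DRW,BHHS}. Clarke and Ram\'{\i}rez-Ros~\cite{CR} proved that every circular polygon has symbolic dynamics near the boundary of its phase space. Their result is topological, and it leaves open whether chaos occupies positive area. Our first theorem shows that it can occupy nearly all the area.

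\begin{theorema}\label{thm:A}
For each $k\ge4$ there is $L_0$ with the following property. Given $L\ge L_0$ and $\epsilon>0$, there is $\delta>0$ such that every circular polygon $\Gamma$ with at most $k$ arcs and at Hausdorff distance less than $\delta$ from $\Sigma_L$ satisfies:
\begin{enumerate}[(a)]
\item The billiard map has an ergodic component of measure greater than $1-\epsilon$ on which the Lyapunov exponents are non-zero; and
\item $|h(\Gamma)-h(\Sigma_L)|<\epsilon$ and $h(\Gamma)>2\log L/(L+\pi)$.
\end{enumerate}
\end{theorema}

The simplest examples have four arcs and two axes of symmetry. For $R>1+L/2$, let $E_{L,R}$ be the \emph{pseudo-ellipse} with two arcs of radius $1$ centred at $(\pm L/2,0)$ and two arcs of radius $R$. It tends to $\Sigma_L$ as $R\to+\infty$.

\begin{corollarya}\label{cor:B}
If $L$ is large enough, then $h(E_{L,R})>0$ for all sufficiently large $R$, and $h(E_{L,R})\to h(\Sigma_L)$ as $R\to+\infty$.
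\end{corollarya}

The proof does not use the jumps of the curvature, so it also answers part (b) of Gutkin's problem.

\begin{theorema}\label{thm:C}
For each $\epsilon>0$ there is a non-empty open set, in the space of closed convex $C^6$ curves of positive curvature, in which every billiard has an ergodic component of measure greater than $1-\epsilon$ with non-zero Lyapunov exponents.
\end{theorema}

This open set contains real-analytic curves. By Lazutkin's theorem~\cite{La}, their billiards also have invariant curves that fill a set of positive measure. Thus chaotic and quasi-periodic motions coexist in them, and $\epsilon$ cannot be taken equal to zero. See Theorem~\ref{thm:main} in Section~\ref{sec:tame} for a statement that contains all three results.

We now compare these results with earlier work.
\begin{enumerate}[(i)]
\item \emph{Tables with corners.} Some asymmetric lemons are hyperbolic~\cite{BZZ,JZ}, and Fan and Hasselblatt~\cite{FH} recently proved that sufficiently asymmetric ones are ergodic. Lemons are strictly convex, but they have two corners. These proofs use invariant cone fields, as in~\cite{Wo}.
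\item \emph{Smooth tables.} Generic analytic convex billiards have horseshoes~\cite{BFLS}, whereas the existence of a smooth strictly convex table with positive metric entropy is recorded as open in~\cite{DLG}. Smoothing a stadium can create elliptic islands~\cite{BG}, and an island rules out a global strictly invariant cone field.
\item \emph{Circular polygons.} B\'alint, Hal\'asz, Hern\'andez-Tahuil\'an and Sanders~\cite{BHHS} conjectured that some circular $4$-gons near skewed stadia are ergodic. Near long stadia, Theorem~\ref{thm:A} gives ergodicity outside a set of small measure.
\item \emph{Area-preserving maps.} Berger and Turaev~\cite{BT} created positive entropy by specially designed perturbations. A recent preprint of OpenAI~\cite{OA} proves that the standard map has positive entropy for all large parameters, and Slijep\v{c}evi\'c~\cite{Sl} made that result quantitative. These two papers are the closest to ours in method.
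\end{enumerate}
Our constant $L_0$ is very large and our $\delta$ is not explicit. We do not treat short stadia, so the one-parameter family of~\cite{BS}, which starts at $\Sigma_2$, is not covered. Whether every circular polygon has positive entropy, and whether some circular polygon is ergodic, remain open.

Here are the main ideas of the proof. Let $F$ be the return map to the two round ends of the table. In the stadium, $F$ preserves a cone and expands it by a factor at least $L$. In a nearby table this fails on a small set, where we only know an integrability bound. An orbit may leave that set with its expanded direction almost equal to the direction that the future will contract. Its accumulated growth is then \emph{cancelled}. We control this in three steps.

First, long cancellations are exponentially rare. At each scale $L^{-j}$, the direction contracted in the future varies like a rescaled copy of $\sqrt{1-p^2}$. The direction contracted in the past does the same with the opposite sign, because time reversal changes the orientation. So the difference of the two directions is well approximated by a function whose fourth derivative has a definite sign, no matter what happened in the small set. This is our \emph{fundamental lemma}.

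Second, the points where growth fails in the future lie in thin strips, and those where it fails in the past lie in transverse strips. Hence the probability of failing on both sides is at most a constant times a product of two one-sided probabilities.

Third, we follow one tangent vector and mark the times at which its length, suitably discounted, sets a new record. By the first step, a fixed fraction of almost any long run without records fails on both sides. So the density $x$ of non-records satisfies $x\le\epsilon+Cx^2$, and this keeps $x$ small forever.

The idea of combining a cancellation estimate, proved at matched scales on the two sides, with a product estimate is due to~\cite{OA}. We do not use any result of~\cite{OA,Sl}, which concern a smooth map with an explicit global formula. The sign argument replaces their analysis of the sine function. The record argument replaces their balance across scales, and it tolerates singularities and unbounded derivatives.

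The paper is organised as follows. Section~\ref{sec:tame} reduces the results to one theorem about sequences of tables, and Section~\ref{sec:return} describes the return map. The fundamental lemma is proved in Section~\ref{sec:fund}. The three steps above occupy Sections~\ref{sec:canc}, \ref{sec:strips} and~\ref{sec:records}. Section~\ref{sec:end} constructs the ergodic component and estimates the entropy. An integrability lemma is left to the appendix.

\section{Circular polygons and tame limits}\label{sec:tame}

In this section we introduce a notion of convergence that covers both circular polygons and smooth curves.

An \emph{oval} is a closed convex $C^1$ curve made of finitely many compact $C^6$ arcs of positive curvature. Given a point $s$ of an oval, let $\varrho(s)$ be the supremum of the numbers $\varrho\in(0,1]$ such that the arc of length $2\varrho$ centred at $s$ is $C^6$, and the curvature and its first four derivatives are bounded by $1/\varrho$ on that arc. The \emph{junctions} of $\Sigma_L$ are the four points $(\pm L/2,\pm1)$.

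\begin{definition}
A sequence of ovals $\Gamma_\nu$ converges \emph{$k$-tamely} to $\Sigma_L$ when:
\begin{itemize}
\item[(T1)] It converges to $\Sigma_L$ in the Hausdorff distance;
\item[(T2)] There is a set $Z\subset\Sigma_L$ of at most $k$ points, containing the junctions, such that near each point of $\Sigma_L\setminus Z$ the curves converge as $C^6$ graphs; and
\item[(T3)] The functions $\log\varrho_\nu$ are uniformly integrable with respect to arc length.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:main}
For each $k\ge4$ there is $L_0$ such that, if $L\ge L_0$ and $\Gamma_\nu\to\Sigma_L$ $k$-tamely, then:
\begin{enumerate}[(a)]
\item For large $\nu$, the billiard map of $\Gamma_\nu$ has an ergodic component with non-zero Lyapunov exponents, whose measure tends to one; and
\item $\lim_\nu h(\Gamma_\nu)=h(\Sigma_L)>2\log L/(L+\pi)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}]
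It suffices to check that any sequence of circular polygons with at most $k$ arcs that satisfies (T1) has a $k$-tame subsequence. Choose a subsequence whose nodes (the endpoints of the arcs) converge, and let $Z$ be the set of their limits. Near a point of $\Sigma_L\setminus Z$, each $\Gamma_\nu$ is a single circular arc, so uniform convergence implies smooth convergence. In particular, $Z$ contains the junctions. On an arc of radius $r$, the distance $t$ along the curve to the nearest node is at most $\pi r$. Hence $\varrho\ge\min\{1,t/\pi\}$, which gives (T3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $R_\nu\to+\infty$, and convolve the support function of $E_{L,R_\nu}$ with an even smooth bump of width $t_\nu$. We get a $C^\infty$ oval $\Gamma_\nu$ with curvature in $[1/R_\nu,1]$. It consists of four circular arcs and four transition arcs of length at most $C_\nu t_\nu$, and $\varrho_\nu\ge t_\nu^4/C_\nu$ everywhere. Here $C_\nu$ does not depend on $t_\nu$. Outside the transition arcs, $\varrho_\nu$ is at least the minimum of $1$ and the distance to them. So $\Gamma_\nu\to\Sigma_L$ $4$-tamely if $t_\nu\to0$ fast enough.

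If $\cU_\nu$ are small enough $C^6$-neighbourhoods of $\Gamma_\nu$, then every sequence $\Gamma'_\nu\in\cU_\nu$ converges $4$-tamely as well. By Theorem~\ref{thm:main}, all curves in $\cU_\nu$ have the required property once $\nu$ is large.
\end{proof}

The rest of the paper proves Theorem~\ref{thm:main}.

\begin{notation}
We fix $\gamma=10^{-3}$, $\alpha=10^{-7}$ and $\beta=\alpha/20$. The positive constants $c,C$ depend only on $k$, and $L$ is large in terms of them. The constants $C_L$ may also depend on $L$. All of them may change from line to line, and none depends on $\nu$. The index $\nu$ is large, and we often omit it. The index $0$ on maps and measures refers to the stadium. Orbits that meet a singularity form a null set, which we ignore.
\end{notation}

We will use several times the following form of the maximal inequality, which is closely related to the lemma of Pliss~\cite{Pl}. If $a_l\ge0$ and $\theta>0$, then
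\begin{equation}\label{eq:max}
\#\Big\{i:\ \sum_{i\le l<i+j}a_l>\theta j\mbox{ for some }j\ge1\Big\}\le\frac1\theta\sum_l a_l,
\end{equation}
and the same holds for windows that end at $i$. To prove it, cover the set from left to right by disjoint windows of this kind.

\section{The return map to the caps}\label{sec:return}

In this section we compute the return map of the stadium. Then we collect in Proposition~\ref{prop:weights} what survives for the ovals $\Gamma_\nu$.

The \emph{caps} of a table are its parts in $\{x>L/2\}$ and $\{x<-L/2\}$. Let $\cD$ be the set of chords that end on a cap and do not start on that cap. A chord entering the right cap has coordinates $(p,\psi)$, where $\psi\in(-\pi/2,\pi/2)$ is its direction and $p=(x-L/2)\sin\psi-y\cos\psi$ for any point $(x,y)$ on it. For the left cap we first rotate the plane by $\pi$. So $\cD$ lies in two copies of the Euclidean plane. The Liouville measure is $dp\,d\psi$, and the whole phase space has area $2|\Gamma|$. Let $\mu$ be the normalised area on $\cD$.

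Let $F:\cD\to\cD$ be the first return map of $f$, and let $\tau$ be the return time. Given $z\in\cD$, follow its trajectory up to the chord that leaves the cap, and let $Iz\in\cD$ be that chord with its direction reversed. Both maps preserve $\mu$, and
\[
I^2={\rm Id},\qquad IFI=F^{-1},\qquad \det DF=1,\qquad \det DI=-1 .
\]

For the stadium, each half of $\cD_0$ is $\{|p|<\cos\psi\}$, so $\cD_0$ has area $8$. Let $n\ge1$ be the number of consecutive impacts on the cap. Each of them preserves $p$ and turns the direction by $2\arccos p$. Unfolding the reflections on the flat sides, we get
\begin{gather*}
\psi_1=\psi+2n\arccos p-\pi \pmod{2\pi},\qquad p_1=p-L\sin\psi_1+2q\cos\psi_1,\\
I_0(p,\psi)=(-p,\psi_1),\qquad F_0(p,\psi)=(-1)^q(p_1,\psi_1),
\end{gather*}
where $q\in\mathbb Z$ is determined by $|p_1|<\cos\psi_1$. Therefore
\begin{equation}\label{eq:diff}
d\psi_1=d\psi-\frac{dp}{\chi},\qquad dp_1=dp-\ell\,d\psi_1,\qquad
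\chi=\frac{\sqrt{1-p^2}}{2n}\le\frac12,
\end{equation}
with $\ell=L\cos\psi_1+2q\sin\psi_1$. Since $\ell\cos\psi_1=L-(p-p_1)\sin\psi_1$, we have $|\ell-L/\cos\psi_1|\le2$. The key property of the cap is the sign in
\begin{equation}\label{eq:sign}
\frac{d^4\chi}{dp^4}=-\frac{3(1+4p^2)}{2n(1-p^2)^{7/2}}<0 .
\end{equation}
We will also need the cone $\cC$ and the vector field $V$ given by
\[
\cC=\{|d\psi|\le|dp|/2\},\qquad V=(\tilde\chi,1),\qquad
\tilde\chi=\big(1/\chi+\cos\psi_1/L\big)^{-1}.
\]

\begin{lemma}\label{lem:cone}
Let $u=(dp,d\psi)\neq0$. Wherever $DF_0$ is defined:
\begin{enumerate}[(a)]
\item $|DF_0u|>|u|$ if $|d\psi|\le|dp|$, and $|DF_0u|\ge1.2L|u|$ if $u\in\cC$;
\item If $|DF_0u|\ge|u|$, then $DF_0u$ lies in the cone $\{|d\psi|\le|dp|/4\}$; and
\item $|DF_0V|\le1.5/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use \eqref{eq:diff} and $\ell\ge L-2$. In the two cases of (a) we have $|d\psi_1|\ge|dp|$ and $|d\psi_1|\ge\frac32|dp|$ respectively, and $|dp_1|\ge\ell|d\psi_1|-|dp|$. In (b), $\ell|d\psi_1|\le|dp_1|+|dp|\le2|DF_0u|$. For $u=V$ we get $d\psi_1=\tilde\chi\cos\psi_1/L$ and $dp_1=\tilde\chi(1-\ell\cos\psi_1/L)$, which gives (c).
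\end{proof}

Next we measure the distance to the singularities. Set $b(p,\psi)=\cos\psi-|p|$. For $z\in\cD_0$, let $d(z)$ be the minimum of $b(z)$, $b(I_0z)$, $b(F_0z)$, $|\sin\psi_1|$, and the distances along $\Sigma_L$ from $Z$ to the $\tau_0(z)$ impact points between the chords $z$ and $F_0z$.

\begin{lemma}\label{lem:dist}
We have $\mu_0\{d<t\}\le Ct$. Besides, there is an absolute constant $A$ such that, if $\rho=(d(z)/2)^A>0$, then:
\begin{enumerate}[(a)]
\item On the disc of radius $\rho$ about $z$, $n$ is constant and the derivatives of $\chi$ and $\psi_1$ of order at most $5$ are bounded by $1/\rho$; and
\item On the closed disc of radius $2\rho/L$ about $z$, $q$ is constant, $d\ge d(z)/2$, and the derivatives of $F_0$ and $I_0$ of orders $1,\ldots,5$ are bounded by $L/(2\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sets $\{b<t\}$ and $\{|\sin\psi|<t\}$ have area at most $Ct$, and $F_0,I_0$ preserve area. The chords that end within distance $t$ of $Z$ have area at most $4kt$, and each of them belongs to a single passage from $\cD_0$ to itself. This proves the first claim.

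The numbers $1-|p|$, $\cos\psi_1$ and $|\sin\psi_1|$ are at least $d$. So $n$ and $|q|/L$ are bounded by an absolute constant times $1/d$. The impacts on the cap have polar angles $\psi-\arcsin p+2i\arccos p$, with $0\le i<n$. Those on the flat sides have abscissae $(p+y\cos\psi_1)/\sin\psi_1$, measured from the centre of the cap, with $y$ odd and $|y|\le2|q|$. Differentiating these formulas and those for $F_0$ and $I_0$ gives (a) and (b).
\end{proof}

Put $\xi_0(z)=\log_L(L/\rho)$. For the oval $\Gamma_\nu$, let $\xi_\nu(z)$ be the least $\xi\ge1$ such that $F_\nu$ and $I_\nu$ are defined and $C^5$ on the open disc of radius $L^{-\xi}$ about $z$, with derivatives of orders $1,\ldots,5$ bounded by $L^\xi$.

The set $\{d\ge t\}$ is compact for $t>0$. Until they return to $\cD_0$, its trajectories hit the stadium transversally and away from $Z$. By (T1) and (T2),
\begin{equation}\label{eq:conv}
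F_\nu\to F_0\mbox{ and }I_\nu\to I_0\mbox{ in }C^5,\qquad
\tau_\nu=\tau_0\mbox{ and }\xi_\nu\le\xi_0\mbox{ for large }\nu,\qquad\mbox{on }\{d\ge t\}.
\end{equation}
In particular, $F_\nu^i\to F_0^i$ almost everywhere, together with derivatives, for each $i$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:UI}
The functions $\xi_\nu$ are uniformly integrable.
\end{lemma}

By Lemma~\ref{lem:dist} we can fix $\eta>0$, depending only on $k$, such that $\int_{\{d\le\eta\}}\xi_0\,d\mu_0<\beta/800$ for all $L\ge3$. The \emph{good set} is $\cG=\{d\ge\eta\}$. As $L$ is large, $\xi_0\le1+\beta$ on $\cG$. We define the \emph{weights}
\[
\phi_\nu=\phi^*_\nu+\phi^*_\nu\circ I_\nu,\qquad
\phi^*_\nu=\xi_\nu\mathbf 1_{\cD_\nu\setminus\cG},\qquad\qquad
\phi_0=\phi_0^*+\phi_0^*\circ I_0,\qquad \phi_0^*=\xi_0\mathbf 1_{\{d\le\eta\}}.
\]
Thus $\phi\circ I=\phi$, and $\phi$ takes values in $\{0\}\cup[1,+\infty]$. Let $\cK$ be the set of points of $\cD$ where
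\begin{equation}\label{eq:K}
u\in\cC\ \Rightarrow\ |DFu|\ge L|u|,\qquad\qquad |DFu|\ge2|u|\ \Rightarrow\ DFu\in\cC .
\end{equation}
Given $N\in\mathbb N$, let $\cT=\cT_N$ be the set of $z\in\cD$ such that either one of the points $F^iz$, $IF^iz$ with $|i|\le N$ is outside $\cK$, or
\[
\sum_{|i|\le j}\phi(F^iz)>\beta j/100\qquad\mbox{for some }j\ge N .
\]
Note that $I\cT=\cT$. A quantity $\epsilon_{N,\nu}\ge0$ is \emph{negligible} when $\lim_{N\to\infty}\limsup_{\nu\to\infty}\epsilon_{N,\nu}=0$.

\begin{proposition}\label{prop:weights}
The following properties hold for large $\nu$.
\begin{itemize}
\item[{\rm(P1)}] Let $M(z)=L^{1+\beta+\phi(z)}$. The maps $F$ and $I$ are $C^5$ on the disc of radius $1/M(z)$ about $z$, with derivatives of orders $1,\ldots,5$ bounded by $M(z)$.
\item[{\rm(P2)}] If $\phi(z)=0$, then $z\in\cG\subset\cK$, and $DF(z)$, $DI(z)$ are within $L^{-2}$ of $DF_0(z)$, $DI_0(z)$. In particular, $|DF(z)V(z)|\le2/L$.
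\item[{\rm(P3)}] $\mu(\cD\setminus\cK)\to0$ as $\nu\to\infty$, and $\mu(\cT)$ is negligible.
\end{itemize}
\end{proposition}

\begin{proof}
Everything except the last claim follows from \eqref{eq:conv} and Lemma~\ref{lem:cone}. For the last claim we only have to consider the condition on $\phi$.

Let $\theta=\beta/400>\int\phi_0\,d\mu_0$ and $\Phi_\nu=\frac1l\sum_{0\le i<l}\phi_\nu\circ F_\nu^i$, and define $\Phi_0$ likewise. The map $F_0$ is ergodic by~\cite{Bu}, so $\int(\Phi_0-\theta)^+d\mu_0\to0$ as $l\to\infty$. By \eqref{eq:conv}, $\limsup_\nu\Phi_\nu\le\Phi_0$ almost everywhere. By Lemma~\ref{lem:UI} and Fatou's lemma, $\limsup_\nu\int(\Phi_\nu-\theta)^+d\mu$ is as small as we like when $l$ is large. If $j\ge N\ge l$, then
\[
\sum_{|i|\le j}\phi(F^iz)\le\sum_{-j-l<i\le j}\Phi_\nu(F^iz)\le3\theta j+\sum_{|i|\le2j}(\Phi_\nu-\theta)^+(F^iz).
\]
The maximal ergodic theorem shows that the last sum is at most $\theta j$ for all $j$, outside a set of measure $C\int(\Phi_\nu-\theta)^+d\mu$.
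\end{proof}

\section{The fundamental lemma}\label{sec:fund}

In this section we study the direction contracted by a long composition, as a function of the initial point on a short segment.

A \emph{chain} of length $J$ is a sequence of maps $g_0,\ldots,g_{J-1}$ with $g_0\in\{F,I\}$ and $g_i=F$ for $i\ge1$. Fix a positively oriented orthonormal basis $e_1,e_2$. Given $z\in\cD$, let $z_i=g_{i-1}\circ\cdots\circ g_0(z)$ and let $A_i$ be the derivative of this composition at $z$. We set
\[
u_i=A_ie_1,\qquad \Lambda_i=|u_i|,\qquad M_i=M(z_i),\qquad Q_i=M_i\Lambda_i/\Lambda_{i+1}\ge1 .
\]
Let $\sigma_i$ be the number such that $A_i(\sigma_ie_1+e_2)$ is orthogonal to $u_i$, so $\sigma_0=0$. If $u^\perp$ is the rotation of $u$ by $\pi/2$, then for all $\sigma\in\mathbb R$
\begin{equation}\label{eq:orth}
A_i(\sigma e_1+e_2)=(\sigma-\sigma_i)u_i+(\det A_i)\,u_i^\perp/\Lambda_i^2 .
\end{equation}
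Applying $Dg_i$ to this identity, with $\sigma=\sigma_{i+1}$, gives
\begin{equation}\label{eq:inc}
\sigma_{i+1}-\sigma_i=-(\det A_i)\,\frac{\langle Dg_i\,u_i^\perp,Dg_i\,u_i\rangle}{|u_i|^2\,|Dg_i\,u_i|^2},\qquad
|\sigma_{i+1}-\sigma_i|\le\frac{M_i}{\Lambda_i\Lambda_{i+1}}=\frac{Q_i}{\Lambda_i^2}.
\end{equation}

\begin{definition}
The \emph{loss} at step $i$ is $\zeta_i=\log_LQ_i+\beta+\phi(z_i)$. An index $j\in[0,J]$ is \emph{good} for $z$ when the average of the losses is at most $\gamma$ on every non-empty window $[i,j)$ or $[j,i)$ contained in $[0,J)$.
\end{definition}

If $j$ is good and $[i,i')$ is one of these windows, then
\begin{equation}\label{eq:good}
L^{(1-\gamma)(i'-i)}\le\Lambda_{i'}/\Lambda_i\le L^{(1+\gamma)(i'-i)},\qquad
\prod_{i\le l<i'}Q_l\le L^{\gamma(i'-i)} .
\end{equation}
Besides, $\phi(z_{j-1})=\phi(z_j)=0$ when $0<j<J$.

\begin{lemma}[Fundamental Lemma]\label{lem:fund}
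Let $j$ be a good index for $z$, with $2\le j<J$, and let $\Lambda=\Lambda_j(z)$. On the segment $z(t)=z+te_1$, $|t|\le L^{-2\gamma}/\Lambda$, we have $\Lambda/2\le\Lambda_j(z(t))\le2\Lambda$, and there is a $C^4$ function $\Theta(t)$ such that:
\begin{enumerate}[(a)]
\item $(\det A_j)\,\Theta''''(t)\le-L^{-\gamma}\Lambda^2$ for all $t$; and
\item $|\sigma_J(z(t))-\Theta(t)|\le L^{-2+5\gamma}\Lambda^{-2}$ whenever $j$ is also good for $z(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first three steps, $\Lambda_i$ and $Q_i$ are evaluated at $z$. We set $\lambda_i=\Lambda_i/\Lambda$ and $\theta_i=L^{-(1-3\gamma)(j-i)}$, and we use the variable $x=\Lambda t$, so $|x|\le L^{-2\gamma}$.

\emph{Step 1: The images of the segment are almost straight.} Consider
\[
c_i(x)=\frac{z_i(t)-z_i}{\lambda_i},\qquad
\hat g_i(y)=\frac{g_i(z_i+\lambda_iy)-z_{i+1}}{\lambda_{i+1}} .
\]
Then $c_0$ is linear, $|c_i'(0)|=1$ and $c_{i+1}=\hat g_i\circ c_i$. By (P1) and \eqref{eq:good}, for $i<j$ and $1\le l\le5$ we have $\|D^l\hat g_i\|\le Q_i\lambda_i^{l-1}$ on the disc of radius $1/(Q_i\lambda_{i+1})\ge L^{-\gamma}$.

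Define $\epsilon_0=0$ and $\epsilon_{i+1}=C_0Q_i\max\{\epsilon_i,\lambda_i\}$, where $C_0\le L^\gamma$ is a large absolute constant. By \eqref{eq:good},
\[
\epsilon_{i+1}\le\max_{i'\le i}\ \lambda_{i'}\prod_{i'\le l\le i}C_0Q_l\le\theta_i\qquad(i<j).
\]
We claim that $|c_i^{(l)}|\le\epsilon_i^{l-1}$ for $2\le l\le5$ and $i\le j$. If this holds for some $i<j$, then $\frac12\le|c_i'|\le2$ and $|c_i|\le2L^{-2\gamma}$, so $c_{i+1}$ is defined. The derivative $c_{i+1}^{(l)}$ is a sum of terms $D^m\hat g_i(c_i^{(l_1)},\ldots,c_i^{(l_m)})$ with $l_1+\cdots+l_m=l$, and each is at most $2^mQ_i\lambda_i^{m-1}\epsilon_i^{l-m}$. This proves the claim by induction. It also gives the bounds on $\Lambda_j(z(t))=\Lambda|c_j'(x)|$.

\emph{Step 2: The earlier increments contribute little.} For $i<j$, formula \eqref{eq:inc} along the segment reads
\[
\sigma_{i+1}-\sigma_i=-\frac{\det A_i}{\Lambda_i^2}\cdot
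\frac{\langle D\hat g_i(c_i)\,(c_i')^\perp,\,c_{i+1}'\rangle}{|c_i'|^2\,|c_{i+1}'|^2}.
\]
The numbers $\lambda_i,\epsilon_i,\epsilon_{i+1}$ are at most $\theta_i$. So the fourth $x$-derivative of this increment is bounded by
\[
CQ_i\theta_i^4\Lambda_i^{-2}\le C\Lambda^{-2}L^{-(2-15\gamma)(j-i)}.
\]
Summing over $i$, we get $|d^4\sigma_j/dx^4|\le\Lambda^{-2}/L$.

\emph{Step 3: The last increment has a sign.} The points $z_{j-1}$ and $z_j$ belong to $\cG$. By \eqref{eq:diff} and (P2), the $\psi$-component of $u_j$ is at most $C\Lambda_{j-1}\le CL^{-1+\gamma}\Lambda$. Together with Step 1, this shows that $c_j'$ is within $CL^{-1+3\gamma}$ of $(\pm1,0)$ in the $C^4$ norm.

The curve $z_j(t)=z_j+c_j(x)$ stays in the disc of Lemma~\ref{lem:dist}(a) about $z_j$. On that disc $\|\chi\|_{C^5}\le C$, $\|\tilde\chi-\chi\|_{C^4}\le C/L$, and $d^4\chi/dp^4\le-c$ by \eqref{eq:sign}. Define $\Theta(t)$ by asking that $A_j(\Theta e_1+e_2)$ be parallel to $V(z_j(t))$. By \eqref{eq:orth},
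\[
(\det A_j)\,\Lambda^2(\Theta-\sigma_j)=-\frac{\det((c_j')^\perp,V)}{|c_j'|^2\det(c_j',V)}
=\chi(p_j\pm x)+O(L^{-1+3\gamma})
\]
in the $C^4$ norm, where $p_j$ is the first coordinate of $z_j$. With Step 2, we get $(\det A_j)\,d^4\Theta/dx^4\le-c\Lambda^{-2}/2$ for either sign $\pm$. This is (a).

\emph{Step 4: The remainder.} Suppose that $j$ is good for $z(t)$, and evaluate everything at $z(t)$. We know that $|\Theta-\sigma_j|\le C\Lambda^{-2}$, so $|A_j(\Theta e_1+e_2)|\le C/\Lambda$. This vector is parallel to $V$, so (P2) gives $|A_{j+1}(\Theta e_1+e_2)|\le C/(L\Lambda)$. By \eqref{eq:orth}, \eqref{eq:inc} and \eqref{eq:good},
\[
|\Theta-\sigma_{j+1}|\le\frac{C}{L\Lambda\Lambda_{j+1}}\le CL^{-2+\gamma}\Lambda^{-2},\qquad
|\sigma_J-\sigma_{j+1}|\le\sum_{j<i<J}\frac{Q_i}{\Lambda_i^2}\le CL^{-2+4\gamma}\Lambda^{-2}.
\]
This proves (b).
\end{proof}

\section{Scarcity of cancellations}\label{sec:canc}

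In this section we show that a vector is rarely contracted at nearly the full rate in both directions of time. The scheme of matching scales and nesting the resulting covers follows~\cite{OA}.

Let $\cX_J$ be the set of $z\in\cD$ such that $\sum_{|i|\le J}\phi(F^iz)\le\alpha J$ and, for some unit vector $v$,
\[
|DF^J(z)v|\le L^{-(1-\alpha)J},\qquad |DF^{-J}(z)v|\le L^{-(1-\alpha)J}.
\]

\begin{proposition}\label{prop:canc}
There is an absolute constant $J_0$ such that $\mu(\cX_J)\le e^{-J}$ for all $J\ge J_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: Two chains.} Take for $e_1,e_2$ either the standard basis or its rotation by $\pi/2$. For one of these two choices, $v$ is parallel to $\sigma e_1+e_2$ with $|\sigma|\le1$. We fix the basis and a line parallel to $e_1$, and let $X$ be the set of points of $\cX_J$ on that line for which the basis has this property. By Fubini's theorem, it suffices to bound the length of $X$.

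We use the chain $F,\ldots,F$ of length $J$, marked with $+$, and the chain $I,F,\ldots,F$ of length $J+1$, marked with $-$. The second one composes to $F^JI=IF^{-J}$. Note that $\det A_j^\pm=\pm1$ for $j\ge1$.

Let $z\in X$. Along each chain the weights add up to at most $2\alpha J$, and by (P1) the image of $v$ has length at most $L^{-(1-3\alpha)J}$. By \eqref{eq:orth}, the final value of $\Lambda^\pm$ is at least $L^{(1-4\alpha)J}$, and the final values of $\sigma^\pm$ satisfy
\begin{equation}\label{eq:match}
|\sigma^+_J-\sigma^-_{J+1}|\le2L^{-(2-8\alpha)J}.
\end{equation}
Since $\zeta_i=1+2\beta+2\phi(z_i)-\log_L(\Lambda_{i+1}/\Lambda_i)$, the total loss of each chain is at most $12\alpha J$. By \eqref{eq:max}, each chain has at most $24\alpha J/\gamma=0.0024J$ indices that are not good.

\emph{Step 2: Most levels are clean.} A \emph{level} is a multiple $\kappa$ of $10$ in $[10,J/2]$. It is \emph{clean} for $z$ if, in both chains, some index has $\log_L\Lambda_j\in[\kappa,\kappa+2]$ and all indices with $\log_L\Lambda_j\in[\kappa-2,\kappa+4]$ are good. An index that is not good spoils at most one level. A step that jumps over $[\kappa,\kappa+2]$ has weight $\phi(z_i)\ge1$, and it jumps over at most $2\phi(z_i)$ levels. So every $z\in X$ has at least $0.04J$ clean levels. Let $X_\kappa$ be the set of points of $X$ for which $\kappa$ is clean.

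\emph{Step 3: $X_\kappa$ is locally small.} Let $z\in X_\kappa$. Choose $j^+$ with $\log_L\Lambda^+_{j^+}\in[\kappa,\kappa+2]$. At a good index, $\log_L\Lambda_j$ differs from its neighbours by at most $1+\gamma$. So there is $j^-$ with
\[
\big|\log_L\Lambda^-_{j^-}-\log_L\Lambda^+_{j^+}\big|\le(1+\gamma)/2 .
\]
Both indices are good, and \eqref{eq:good} shows that $2\le j^\pm<J$. Let $\Lambda\in[L^\kappa,L^{\kappa+3}]$ be the larger of $\Lambda^\pm_{j^\pm}$, and let $r(z)=L^{-2\gamma}/\Lambda$.

Lemma~\ref{lem:fund} gives two functions $\Theta^\pm$ on $|t|\le r(z)$. The determinants have opposite signs, so the two fourth derivatives cannot cancel:
\[
(\Theta^+-\Theta^-)''''\le-L^{-\gamma}\Lambda^2 .
\]
Suppose that $z(t)\in X_\kappa$. The values $\Lambda^\pm_{j^\pm}$ at $z(t)$ are within a factor $2$ of those at $z$, so $j^\pm$ are good for $z(t)$. Lemma~\ref{lem:fund}(b) and \eqref{eq:match} give
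\[
|\Theta^+(t)-\Theta^-(t)|\le2L^{-2+5\gamma}L^{1+\gamma}\Lambda^{-2}+2L^{-(2-8\alpha)J}\le L^{-1+7\gamma}\Lambda^{-2}.
\]
If $|g''''|\ge B$ on an interval, then $\{|g|\le\delta\}$ consists of at most five intervals, of total length at most $C(\delta/B)^{1/4}$. (Use Rolle's theorem and a fourth divided difference.) Hence the points of $X_\kappa$ within distance $r(z)$ of $z$ lie in five intervals of total length at most $CL^{-1/4+4\gamma}r(z)$.

\emph{Step 4: Nesting.} Let $\delta_\kappa$ be the power of $2$ in $(L^{-\kappa}/2,L^{-\kappa}]$. Let $Y_\kappa$ be the union of the dyadic intervals of length $\delta_{\kappa+10}$ that meet $X_\kappa$. Let $U$ be a dyadic interval of length $\delta_\kappa$. Since $L^{-\kappa-4}\le r(z)\le|U|$, we can cover $X_\kappa\cap U$ by finitely many of the intervals of radius $r(z)$ about its points, with overlap at most two. Their total length is at most $6|U|$. By Step 3,
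\[
|Y_\kappa\cap U|\le CL^{-1/4+4\gamma}|U|\le L^{-1/5}|U| .
\]
The grids are nested, so the intersection of $l$ different sets $Y_\kappa$ has length at most $CL^{-l/5}$. There are at most $2^J$ sets of levels. By Step 2, $|X|\le C2^JL^{-0.008J}$, and the proposition follows because $L$ is large.
\end{proof}

\section{Stable strips}\label{sec:strips}

In this section we show that failures of growth in the future and in the past are independent up to a constant factor. From now on we use the chain $F,F,\ldots$ and the standard basis $e_1=\partial_p$, $e_2=\partial_\psi$. Let
\[
\cY=\Big\{z\in\cD:\ \sum_{0\le i<j}\phi(F^iz)\le\beta j\mbox{ for all }j\ge1\Big\}.
\]
If $z\in\cY$, then $\phi(z)=0$, $M_j\le L^{1+2\beta+\beta j}$ and $\Lambda_j\le L^{(1+2\beta)j}$.

\begin{lemma}\label{lem:stable}
Suppose that
\begin{equation}\label{eq:hyp}
z\in\cY,\qquad m\ge1,\qquad \Lambda_j\ge L^{(1-4\beta)j}\quad\mbox{for all }j\le m .
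\end{equation}
Let $s=\sigma_me_1+e_2$. Then $|\sigma_m-\chi(z)|\le L^{-1/2}$ and $|A_js|\le L^{1-(1-11\beta)j}$ for all $j\le m$.
\end{lemma}

\begin{proof}
By \eqref{eq:inc}, $|\sigma_m-\sigma_j|\le2L^{6\beta-(2-9\beta)j}$. The second claim now follows from \eqref{eq:orth}. For the first one, take $j=1$ and note that $|\sigma_1-\tilde\chi(z)|\le2/(L\Lambda_1)$ by \eqref{eq:orth} and (P2).
\end{proof}

Under hypothesis \eqref{eq:hyp}, we define the \emph{strips} and their \emph{width} by
\[
\cS(z,m,r)=\{y:\ |F^jy-F^jz|<rL^{-j/2}\mbox{ for }0\le j\le m\},\qquad
w=\min_{j\le m}\frac{L^{-j/2}}{\Lambda_j(z)} .
\]

\begin{lemma}\label{lem:strip}
There is $r>0$, depending only on $L$, such that \eqref{eq:hyp} and $m\ge40$ imply:
\begin{enumerate}[(a)]
\item $\|DF^j(y)\|\le C_L\Lambda_j(z)$ for all $y\in\cS(z,m,2r)$ and $j\le m$;
\item The difference $(\Delta p,\Delta\psi)$ of any two points of $\cS(z,m,2r)$ satisfies
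$|\Delta p-\sigma_m\Delta\psi|\le|\Delta\psi|/L+C_Lw$; and
\item $\cS(z,m,r)$ contains the $(w/C_L)$-neighbourhood of a Lipschitz graph $p=G(\psi)$ through $z$, defined for $|\psi-\psi(z)|\le1/C_L$, with $|G'-\sigma_m|\le1/L$.
\end{enumerate}
In particular, both strips have area between $w/C_L$ and $C_Lw$.
\end{lemma}

\begin{proof}
Near $z_j$ we use the coordinates $z_j+P_j(X,Y)$, where the matrix $P_j$ has columns $L^{-j}A_je_1$ and $L^jA_js$. Then $\det P_j=1$, $\|P_j^{\pm1}\|\le2L^{1+11\beta j}$, and $DF(z_j)$ becomes ${\rm diag}(L,1/L)$. By (P1), if $r$ is small, then on the disc of radius $2rL^{-j/2}$ about $z_j$ the derivative of $F$ in these coordinates is within $\delta L^{-j/4}$ of that matrix, where $\delta=L^{-2}$.

So the coordinates of the difference of two orbits in $\cS(z,m,2r)$, or of a tangent vector along one such orbit, satisfy
\begin{equation}\label{eq:lin}
|X_{j+1}-LX_j|,\ |Y_{j+1}-Y_j/L|\le\delta L^{-j/4}\max\{|X_j|,|Y_j|\}.
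\end{equation}
Here $X_0=\Delta p-\sigma_m\Delta\psi$ and $Y_0=\Delta\psi$. Put $B=\max\{|X_0|,|Y_0|\}$. By induction, $|X_j|\le2L^jB$ and $|Y_j|\le L^{3j/4}B$. In the Euclidean norm, the first column of $P_j$ thus contributes at most $2\Lambda_jB$ and the second at most $L^{1-j/5}\Lambda_jB$. This proves (a).

The cone $|Y|\le L|X|$ is invariant under \eqref{eq:lin}. If $(X_0,Y_0)$ lies in it, then $|X_j|\ge L^j|X_0|/2$, so the Euclidean norm at any time $j\ge20$ is at least $\Lambda_j|X_0|/4$. The bounds on $\Lambda_j$ show that the minimum defining $w$ is attained at some $j\ge m/2\ge20$. Hence $|X_0|\le16rw$ for a difference in the cone. Outside the cone, $|X_0|\le|Y_0|/L$. This proves (b).

Consider the squares $\cQ_j=\{|X|,|Y|\le r'L^{-3j/5}\}$. If $r'$ is small in terms of $L$, then $\cQ_j$ lies within distance $rL^{-j/2}/2$ of $z_j$. By \eqref{eq:lin}, any path that crosses $\cQ_j$ from left to right has a subpath whose image crosses $\cQ_{j+1}$ from left to right. So each horizontal line in $\cQ_0$ contains a point whose orbit visits $\cQ_0,\ldots,\cQ_m$ and has $X_m=0$. The difference of two distinct such points is not in the invariant cone. Therefore these points form the graph in (c). By (a) and continuity, any point within distance $w/C_L$ of this graph follows the orbit of a point of the graph within distance $rL^{-j/2}/4$ for $j\le m$. So it lies in $\cS(z,m,r)$.
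\end{proof}

\begin{definition}
A point $z$ is \emph{regular up to time $T$} when $z\in\cY$ and $\Lambda_j\ge L^{(1-\beta)j}$ for all $j\le T$. For $z\in\cY$, let $m(z)$ be the first time at which this inequality fails. Given $N$, we set
\[
\cA_T=\{z\in\cY:N\le m(z)\le T\},\qquad
\cB_T=\{z:\|DF^j(z)\|<L^{(1-\beta/2)j}\mbox{ for some }j\in[N,T]\}.
\]
\end{definition}

From now on $N$ is large in terms of $L$, and the constants $C_L$ do not depend on $N$ or $T$.

\begin{proposition}\label{prop:product}
For all $T,T'\in\mathbb N$ we have $\cA_T\subset\cB_T$ and
$\mu(\cA_T\cap I\cA_{T'})\le C_L\,\mu(\cB_T)\,\mu(\cB_{T'})$.
\end{proposition}

\begin{proof}
Let $z\in\cA_T$ and $m=m(z)$. Then $\Lambda_m\ge\Lambda_{m-1}/M_{m-1}\ge L^{(1-4\beta)m}$, so \eqref{eq:hyp} holds. Since $\Lambda_m<L^{(1-\beta)m}$ and $m\ge N$, Lemma~\ref{lem:strip}(a) gives $\cS(z,m,r)\subset\cB_T$.

Choose a maximal disjoint family of these strips, taking them in order of increasing $m$. Each $\cS(z,m(z),r)$ meets a chosen strip of no greater order. So the chosen strips with $r$ replaced by $2r$ cover $\cA_T$. Their widths add up to at most $C_L\mu(\cB_T)$. Do the same for $\cA_{T'}$. It remains to prove that two enlarged strips $\cS,\cS'$ of widths $w,w'$ satisfy
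\[
\mu(\cS\cap I\cS')\le C_Lww'.
\]
As $I$ is an area-preserving involution, we may assume that $w\le w'$.

By (P1), (P2) and \eqref{eq:diff}, if $r$ is small, then $DI$ on the $2r$-disc about the centre $z'$ of $\cS'$ is within $1/L$ of the map $(dp,d\psi)\mapsto(-dp,\,d\psi-dp/\chi(z'))$, and $\chi(z')\ge c$. It follows that
\begin{equation}\label{eq:trans}
DI\,(\sigma,1)\in\cC\quad\mbox{on that disc, whenever }|\sigma-\chi(z')|\le2L^{-1/2},
\end{equation}
and the same holds for averages of $DI$ along segments in the disc. Let $(\Delta p,\Delta\psi)$ be the difference of two points of $\cS\cap I\cS'$. Lemma~\ref{lem:strip}(b), applied to both strips, gives
\[
|\Delta p|\le|\Delta\psi|+C_Lw,\qquad |\Delta\psi|\le|\Delta p|/2+C_Lw'.
\]
So the intersection has vertical extent at most $C_Lw'$ and horizontal sections of length at most $C_Lw$.
\end{proof}

\section{Record times}\label{sec:records}

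In this section we combine the two estimates and obtain growth for all time.

Choose $z\in\cD$ according to $\mu$ and, independently, a uniformly distributed unit vector $v_0\in\cC$. We write $\Prob$ for the resulting probability, and we set
\[
z_i=F^iz,\qquad v_i=DF^i(z)v_0,\qquad H_i=\log_L|v_i|-(1-13\beta)i .
\]
A time $i\ge0$ is a \emph{record} when $H_i\ge H_l$ for all $0\le l\le i$. By \eqref{eq:K},
\begin{equation}\label{eq:rec}
i\ge1\mbox{ is a record and }z_{i-1}\in\cK\quad\Longrightarrow\quad v_i\in\cC .
\end{equation}
Moreover, if $i$ is a record, $v_i\in\cC$ and $z_i\in\cK$, then $i+1$ is a record. We consider the mean densities
\[
x_T=\frac1T\sum_{0\le i<T}\Prob(i\mbox{ is not a record}),\qquad
y_T=\frac1T\sum_{0\le i<T}\Prob(v_i\notin\cC)\le x_T+\mu(\cD\setminus\cK).
\]
They do not depend on $N$. For any matrix $A$ of determinant one, $|Av_0|/\|A\|$ is at least the sine of the angle between $v_0$ and the most contracted direction. Hence, for any $z$ and $i$,
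\begin{equation}\label{eq:random}
\Prob\big(|v_i|\le t\|DF^i(z)\|\ \big|\ z\big)\le Ct .
\end{equation}

The first lemma bounds one-sided failures in terms of $y_T$.

\begin{lemma}\label{lem:B}
$\frac1T\sum_{0\le i<T}\mu(\cB_i)\le\mu(\cT)+10y_T/\beta$.
\end{lemma}

\begin{proof}
By (P1), (P2) and $\|DF^{-1}\|=\|DF\|$ for the pointwise matrices,
\[
\log_L\big(|v_{l+1}|/|v_l|\big)\ge1-3\cdot\mathbf 1_{\{v_l\notin\cC\}}-4\phi(z_l).
\]
If $z_i\in\cB_{T-1-i}\setminus\cT$, then $|v_{i+j}|<L^{(1-\beta/2)j}|v_i|$ for some $j\in[N,T-1-i]$. The weights on $[i,i+j)$ add up to at most $\beta j/100$. So $v_l\notin\cC$ for more than $\beta j/10$ times $l$ in that window. Apply \eqref{eq:max} and take expectations.
\end{proof}

The second lemma says that a non-record is a failure in the past. We call a time $i$ \emph{unlucky} when $i\ge N$ and $|v_i|<L^{-\beta i}\|DF^i(z)\|$. By \eqref{eq:random}, this has probability at most $CL^{-\beta N}$.

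\begin{lemma}\label{lem:back}
If $z_i\notin\cT$, the time $i$ is not unlucky, and $Iz_i$ is regular up to time $i$, then $i$ is a record.
\end{lemma}

\begin{proof}
If $i<N$, then $z_0,\ldots,z_{i-1}\in\cK$ and all times up to $i$ are records. Assume that $i\ge N$. Let $A_j,\Lambda_j,s$ refer to the point $Iz_i$, with $m=i$. Write
\[
\hat v=DI(z_i)v_i/|v_i|=Xe_1+Ys,\qquad\mbox{so that}\qquad
v_{i-j}/|v_i|=DI(F^jIz_i)\,A_j\hat v .
\]
By (P1), $|Y|\le L^2$, and the matrix $DI(F^jIz_i)$ and its inverse have norm at most $L^{2+\beta j}$. In particular $\|DF^i(z)\|=\|DF^{-i}(z_i)\|\ge L^{(1-2\beta)i-4}$. As $i$ is not unlucky, $|v_i|\ge L^{(1-3\beta)i-4}$.

Since $A_is$ is orthogonal to $A_ie_1$, we get $|X|\Lambda_i\le|A_i\hat v|\le L^{2+\beta i}/|v_i|$. Hence $|X|\le L^{6-(2-5\beta)i}$. With Lemma~\ref{lem:stable}, for all $j\le i$,
\[
|v_{i-j}|/|v_i|\le L^{2+\beta j}\big(|X|\Lambda_j+|Y||A_js|\big)\le L^{9-(1-12\beta)j}.
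\]
So $H_i>H_{i-j}$ for $N\le j\le i$, and there is a record in $(i-N,i]$. The points $z_{i-N},\ldots,z_{i-1}$ belong to $\cK$. By \eqref{eq:rec} and the remark after it, all later times up to $i$ are records.
\end{proof}

\begin{proposition}\label{prop:quad}
There is a negligible quantity $\epsilon_{N,\nu}$ such that $x_T\le\epsilon_{N,\nu}+C_Lx_T^2$ for all $T\ge1$.
\end{proposition}

\begin{proof}
A \emph{run} is a maximal interval $(a,a+\ell]$ of non-records in $[0,T)$. Then $a$ is a record and $H_{a+\ell}<H_a$. Let $J=\lfloor\beta\ell/10\rfloor$, and let $W$ consist of the first $\lfloor\beta J\rfloor$ times of the run. The run is \emph{short} if $|W|<N$, and \emph{long} otherwise.

\emph{Step 1: Short runs.} By \eqref{eq:rec}, every run has $z_a\notin\cK$, or $a\ge1$ and $z_{a-1}\notin\cK$. Short runs therefore contribute at most $CN\mu(\cD\setminus\cK)$ to $x_T$. This is negligible.

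\emph{Step 2: Exceptional runs.} A long run is \emph{exceptional} when either $a\ge J$ and $z_a\in\cX_J$, or $a<J$ and $|v_{a+10J}|\le L^{-7J}$. For fixed $a$ and $\ell$ this has probability at most $e^{-J}$, by Proposition~\ref{prop:canc} and \eqref{eq:random}. Exceptional runs contribute at most the sum of $\ell e^{-J}$ over the lengths of long runs. This is negligible too.

\emph{Step 3: The other runs begin with failures in the future.} Consider a long run that is not exceptional, and assume that $z_i\notin\cT$ for some $i\in W$. Then
\begin{equation}\label{eq:w}
\sum_{|l-a|\le j}\phi(z_l)\le\beta j/50\qquad\mbox{for all }j\ge|W| .
\end{equation}
We claim that there is no $b\in W$ such that $z_b$ is regular up to time $T-1-b$.

Suppose that there is one. Apply Lemma~\ref{lem:stable} at $z_b$ with $m=a+\ell-b\ge\ell-\beta J$, and write $v_b/|v_b|=Xe_1+Ys$, so $|Y|\le1$. By (P1) and \eqref{eq:w}, the ratio $|v_b|/|v_a|$ lies between $L^{-2\beta J}$ and $L^{2\beta J}$. Hence
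\[
L^{(1-13\beta)\ell}>|v_{a+\ell}|/|v_a|\ge|X|\,\Lambda_m(z_b)\,L^{-2\beta J}\ge|X|\,L^{(1-\beta)\ell-3\beta J},
\]
and so $|X|\le L^{-100J}$. For $J'\in\{J,10J\}$, Lemma~\ref{lem:stable} now gives
\[
|v_{a+J'}|/|v_a|\le L^{2\beta J}\big(L^{-100J+2J'}+L^{1-(1-11\beta)(J'-\beta J)}\big)\le L^{-(1-15\beta)J'}.
\]
If $a\ge J$, then also $|v_{a-J}|\le L^{-(1-13\beta)J}|v_a|$, because $a$ is a record. With \eqref{eq:w}, this means that $z_a\in\cX_J$. If $a<J$, then $|v_a|\le L^{2J}$ by \eqref{eq:w}, so $|v_{a+10J}|\le L^{-7J}$. In both cases the run is exceptional, which proves the claim.

\emph{Step 4: Counting.} A time $i<T$ is \emph{marked} when $z_i\in\cT$, or $i$ is unlucky, or $z_i\in\cA_{T-1-i}\cap I\cA_i$. We claim that at least half of the times in $W$ are marked, for every long run that is not exceptional. This is clear if $z_i\in\cT$ for all $i\in W$, so we may assume \eqref{eq:w}.

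If $i\in W$ and $z_i\notin\cY$, then some window $[i,i+j)$ has weight greater than $\beta j$, and \eqref{eq:w} forces $j<|W|$. These windows lie within distance $2|W|$ of $a$. By \eqref{eq:max} and \eqref{eq:w}, there are at most $|W|/25$ such times. The same bound holds for the times with $Iz_i\notin\cY$.

Take any other $i\in W$, and suppose that $z_i\notin\cT$ and that $i$ is not unlucky. By Step 3, $m(z_i)\le T-1-i$. By Lemma~\ref{lem:back}, $m(Iz_i)\le i$. Both failure times exceed $N$, because the first $N$ iterates of $z_i$ and $Iz_i$ lie in $\cK$ and $e_1\in\cC$. So $i$ is marked, and the claim follows.

Since $\ell\le C|W|$ for long runs, Proposition~\ref{prop:product} gives
\[
x_T\le\mbox{negligible}+\frac{C_L}T\sum_{0\le i<T}\mu(\cB_{T-1-i})\,\mu(\cB_i).
\]
Let $B$ be the right side of Lemma~\ref{lem:B}. The sets $\cB_i$ increase with $i$, so $\mu(\cB_i)\le2B$ for $i\le(T-1)/2$. In each product, one of the two indices is in that range. So the last average is at most $4B^2$. Finally, $B\le10x_T/\beta+\mbox{negligible}$.
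\end{proof}

\begin{corollary}\label{cor:small}
Both $\sup_Tx_T$ and $\sup_Ty_T$ tend to zero as $\nu\to\infty$, and $\mu(\bigcup_T\cA_T)$ is negligible.
\end{corollary}

\begin{proof}
Fix $0<\epsilon<1/(9C_L)$, with $C_L$ as in Proposition~\ref{prop:quad}. Choose $N$ so that $\epsilon_{N,\nu}\le\epsilon$ for all large $\nu$. Since $x_T\le T\mu(\cD\setminus\cK)$, for large $\nu$ we have $x_T\le2\epsilon$ for all $T\le1+1/\epsilon$. If $T\ge1/\epsilon$ and $x_T\le2\epsilon$, then $x_{T+1}\le x_T+1/(T+1)\le3\epsilon$. Hence $x_{T+1}\le\epsilon+9C_L\epsilon^2\le2\epsilon$. This proves the first claim by induction. The second follows from $\cA_T\subset\cB_T$ and Lemma~\ref{lem:B}.
\end{proof}

\section{The chaotic component and its entropy}\label{sec:end}

In this section we finish the proof of Theorem~\ref{thm:main}. Let $\cP_\nu$ be the set of points $z$ such that $z$ and $Iz$ are regular for all time. The next lemma is a version of Hopf's argument, with strips in place of stable manifolds.

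\begin{lemma}\label{lem:hopf}
There is $r_1>0$, depending only on $L$, with the following property. If $U$ is a disc of radius $r_1$ and $\mu(\cP_\nu\cap U)>0$, then $\cP_\nu\cap U$ is contained, up to a null set, in one ergodic component of $F_\nu$.
\end{lemma}

\begin{proof}
It suffices to show that the Birkhoff average $\bar g$ of any continuous compactly supported function $g$ is almost everywhere constant on $\cP_\nu\cap U$. Otherwise there are $a<b$ and sets $U^\pm\subset\cP_\nu\cap U$ of positive measure such that $\bar g>b$ on $U^+$ and $\bar g<a$ on $U^-$. By Egorov's theorem, we may assume that the forward and backward averages converge uniformly on both sets.

Fix a large $m$. Choose a maximal disjoint family of strips $\cS(z,m,r)$ with $z\in U^+$, and another of strips $\cS(Iz',m,r)$ with $z'\in U^-$. The enlarged strips cover $U^+$ and $IU^-$. So the widths in the two families add up to at least $\mu(U^+)/C_L$ and $\mu(U^-)/C_L$.

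By Lemma~\ref{lem:strip}(c), $\cS(z,m,r)$ contains a tube of radius $w/C_L$ about a graph over the $\psi$-axis through $z$, of slope at most $1$. By \eqref{eq:trans}, $I\cS(Iz',m,r)$ contains a tube of radius $w'/C_L$ about a graph over the $p$-axis through $z'$, of slope at most $1/2$. Both graphs extend at least $1/C_L$ on each side. If $r_1$ is small they cross, and the two tubes meet in an area of at least $ww'/C_L$. The union of all these disjoint intersections has measure at least $\mu(U^+)\mu(U^-)/C_L$.

A point $y$ in such an intersection satisfies $|F^jy-F^jz|\le rL^{-j/2}$ and, by (P1), $|F^{-j}y-F^{-j}z'|\le rL^{2+\beta j-j/2}$ for $j\le m$. For large $m$, its forward and backward averages of length $m$ differ by more than $(b-a)/2$. But the difference of these averages tends to zero in measure, by the ergodic theorem. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
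Let $\cP_0$ be the set of $z\in\cD_0$ such that $\sum_{0\le i<j}\phi_0(F_0^{\pm i}z)\le\beta j/2$ for all $j\ge1$ and both signs. It has positive measure by the maximal ergodic theorem.

We claim that the area of $\cP_0\setminus\cP_\nu$ tends to zero. Fix $N$. By \eqref{eq:conv}, almost every $z\in\cP_0$ satisfies, for large $\nu$, the conditions for $z,Iz\in\cY$ with $j\le N$. Outside $\cT$, the conditions with $j\ge N$ hold as well, and so do the growth conditions with $j\le N$. A later failure of growth puts $z$ or $Iz$ in $\bigcup_T\cA_T$. The claim follows from (P3) and Corollary~\ref{cor:small}.

Choose a disc $U$ of radius $r_1$ that meets $\cP_0$ in positive measure. For large $\nu$, let $\cE_\nu$ be the ergodic component of $F_\nu$ that contains $\cP_\nu\cap U$. Its largest exponent is at least $(1-\beta)\log L$. Since $F_0$ is ergodic, finitely many sets $F_0^{-i}(\cP_0\cap U)$ cover $\cD_0$ up to an arbitrarily small measure. The maps $F_\nu^i$ preserve area and converge almost everywhere to $F_0^i$. So the indicator functions of $F_\nu^{-i}(\cP_\nu\cap U)\subset\cE_\nu$ converge in measure to those of $F_0^{-i}(\cP_0\cap U)$. Therefore $\mu(\cE_\nu)\to1$.

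The $f$-orbits of the points of $\cE_\nu$ form an ergodic component of $f$, of area $\int_{\cE_\nu}\tau_\nu\,dp\,d\psi$. Its exponents are those of $F_\nu$ divided by the mean return time, so they are non-zero. By \eqref{eq:conv}, the lower limit of this area is at least $\int_{\cD_0}\tau_0\,dp\,d\psi$. By Kac's formula, that integral equals $2|\Sigma_L|=\lim_\nu2|\Gamma_\nu|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $\lambda_\nu$ be the integral of the largest exponent of $F_\nu$ with respect to $\mu$. Pesin's formula for billiards~\cite{KS} states that the entropy of $f$ is the integral of its largest exponent. Hence
\[
h(\Gamma_\nu)=\frac{{\rm area}(\cD_\nu)}{2|\Gamma_\nu|}\,\lambda_\nu,\qquad
h(\Sigma_L)=\frac{2}{L+\pi}\,\lambda_0 .
\]
By Lemma~\ref{lem:cone}, $\lambda_0\ge\log(1.2L)$. It remains to prove that $\lambda_\nu\to\lambda_0$.

Fix $l\ge1$. The functions $S_l=\sum_{0\le i<l}\log\|DF\|\circ F^i$ are uniformly integrable in $\nu$, by Lemma~\ref{lem:UI}. By subadditivity, $\lambda_\nu\le\frac1l\int\log\|DF_\nu^l\|\,d\mu$. Letting $\nu\to\infty$ and then $l\to\infty$, we get $\limsup_\nu\lambda_\nu\le\lambda_0$.

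For the lower bound, let $G_l(z)$ be the minimum of $\log|DF^l(z)u|$ over unit vectors $u\in\cC$. Then
\[
\log\big(|v_{i+l}|/|v_i|\big)\ge G_l(z_i)-2S_l(z_i)\mathbf 1_{\{v_i\notin\cC\}} .
\]
Take expectations, average over $0\le i<T$, and let $T\to\infty$. The upper limit of the left side is at most $l\lambda_\nu$. By Corollary~\ref{cor:small} and uniform integrability, the contribution of the last term tends to zero as $\nu\to\infty$, uniformly in $T$. Thus $\liminf_\nu\lambda_\nu\ge\frac1l\int G_l\,d\mu_0$, with $G_l$ now computed for the stadium.

By Lemma~\ref{lem:cone}, the most contracted direction of $DF_0^l$ lies outside $\{|d\psi|\le|dp|\}$. So it makes a definite angle with $\cC$, and $G_l\ge\log\|DF_0^l\|-C$. Letting $l\to\infty$ gives $\liminf_\nu\lambda_\nu\ge\lambda_0$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:UI}}\label{app}

Given $B\ge1$, we say that a map is \emph{$B$-bounded} at a point when it is $C^5$ on the disc of radius $1/B$ about that point and its $l$-th derivative there is at most $B^l$ for $1\le l\le5$. By the chain rule, the composition of a $B_1$-bounded map and a $B_2$-bounded map is $CB_1B_2$-bounded.

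Let $\zeta$ be a chord of $\Gamma_\nu$ that ends at the point $s$ with angle of incidence $\theta$. Let $\epsilon(\zeta)$ be the minimum of $\varrho_\nu(s)$, $\sin\theta$ and the distances along $\Gamma_\nu$ from $s$ to the four ends of the caps. The endpoint of a nearby line $(p,\psi)$ solves
\[
(x(s)-L/2)\sin\psi-y(s)\cos\psi=p,
\]
and the $s$-derivative of the left side is $\pm\sin\theta$. The reflected line is an explicit function of $\psi$ and of the point and tangent at $s$. By the implicit function theorem, there is an absolute constant $A'$ such that $f$ is $B(\zeta)$-bounded at $\zeta$, with $B(\zeta)=C_L\epsilon(\zeta)^{-A'}$, and the endpoint does not cross an end of a cap on the corresponding disc. The Liouville measure is $\sin\theta\,d\theta\,ds$. So (T3) implies that $\log B$ is uniformly integrable on the phase spaces of the ovals $\Gamma_\nu$.

Let $z\in\cD_\nu$, and let $t(z)$ be the minimum of $1$ and the distance from $z$ to $\partial\cD_\nu$. Each half of $\cD_\nu$ has the form $\{y_-\cos\psi<p<y_+\cos\psi\}$ with $y_\pm\to\pm1$, so $\log t$ is uniformly integrable. Compose the reflections at $z,fz,\ldots,f^{\tau-1}z$, and shrink the resulting disc so that it and its final image lie in $\cD_\nu$. On this disc no impact crosses an end of a cap. So $F$ and $I$ are given there by fixed compositions of these reflections, followed by a change of chart or a reversal. Therefore
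\[
\xi_\nu(z)\le C_L\Big(1+|\log t(z)|+|\log t(Fz)|+\sum_{0\le i<\tau(z)}\log\big(2B(f^iz)\big)\Big).
\]
In particular, each $\xi_\nu$ is integrable.

Let $\delta>0$. By \eqref{eq:conv}, the functions $\xi_\nu$ are uniformly bounded on $\{d\ge\delta\}$ for large $\nu$. On the rest of $\cD_\nu$, the integral of the last sum equals the integral of $\log2B$ over a set of chords whose area is at most
\[
2|\Gamma_\nu|-\int_{\{d\ge\delta\}}\tau_0\,dp\,d\psi .
\]
This number tends to zero when $\nu\to\infty$ and then $\delta\to0$, by Kac's formula for the stadium. The area of $\cD_\nu\setminus\{d\ge\delta\}$ also tends to zero in that limit. The uniform integrability of $\log B$ and $\log t$ now gives that of $\xi_\nu$. \qed

\end{document}
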